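\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Up}{\operatorname{Up}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

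\begin{document}

\title{A Fra\"iss\'e theorem for symmetric tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kk$ be an algebraically closed field of characteristic zero. We attach a symmetric tensor category over $\kk$ to every class of tensor networks which is hereditary, is closed under amalgamation along minimal cuts, and has finitely many members with a given boundary. The members of the class form bases of the spaces of invariants, and no measure is required. A sparsity condition of Hrushovski type provides such classes for every finite collection of tensor types, including tensors on self-dual objects, which can be contracted with each other indefinitely. As an application, we construct continuum many symmetric tensor categories, each generated by a simple orthogonal object carrying a trilinear form, which have no nontrivial \'etale algebras and whose fundamental groups have zero Lie algebra. In moderate growth only vector spaces and supervector spaces have these two properties.
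\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Symmetric tensor categories of moderate growth in characteristic zero are representation categories of supergroups \cite{De2}, so algebra in them reduces to classical algebra. This reduction, with its analogue in characteristic $p$, is how the Azumaya property of Weyl algebras is proved in \cite[Section~3]{E}. Other results of \cite{E} hold in all symmetric tensor categories, and one would like to know what those look like. The main sources of examples beyond moderate growth are interpolation \cite{De3,K} and oligomorphic groups \cite{HS1}. Both start from a group, which remains visible in the category through its Lie algebra or through \'etale algebras \cite{HS2}.

In this paper we give a general construction which does not start from a group. Its input is a class $\cK$ of tensor networks satisfying analogues of the axioms in Fra\"iss\'e's theorem, with amalgamation taken along minimal cuts. Its output is a symmetric tensor category $\cC_\cK$ in which the networks of $\cK$ are linearly independent and all other networks vanish (Theorem~\ref{main}). Such classes exist for every finite collection of tensor types, and can be chosen to contain any finitely many networks without closed components (Corollary~\ref{allsig}). We prove that $\cC_\cK$ never has nontrivial \'etale algebras (Theorem~\ref{connected}). Already for one trilinear form on an orthogonal object we obtain continuum many categories whose fundamental groups also have zero Lie algebra (Corollary~\ref{many}).

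Two difficulties have to be overcome. When tensors can be contracted with each other, there are usually infinitely many networks with a given boundary. We discard the dense ones, using a control function as in Hrushovski's $\aleph_0$-categorical structures (see \cite{Ev}). The second difficulty is that a network may have several minimal cuts, and then there is no reason for it to factor through one object rather than another. We resolve this by making the region between the extreme minimal cuts into a new object, which we call a \emph{strip}.

Free rigid categories on collections of tensors were studied in \cite{M}. The idea that minimal cuts govern the ranks of tensor networks, and the nesting of minimal cuts used in Lemma~\ref{nest}, are familiar from quantum information theory \cite{CFSSM,HNQ}. The passage from diagrams to an abelian category follows the method of triangular categories \cite{SS} and monoidal Ringel duality \cite{FG}, which is the closest earlier work; see also \cite{CO,FGH}. We include a proof of the version we need.

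Our categories do not settle the conjecture of \cite{CEO} that incompressible categories have moderate growth. They show that a proof cannot proceed by finding an \'etale algebra or an infinitesimal symmetry in every category of larger growth.

Section~\ref{s2} introduces networks and amalgamation classes and states the main theorem. In Section~\ref{s3} we build a rigid category of diagrams between strips, and in Section~\ref{s4} we construct $\cC_\cK$ from it. Section~\ref{s5} treats commutative algebras and derivations in $\cC_\cK$.

\section{Networks and amalgamation classes}\label{s2}

\subsection{Networks}
We fix an algebraically closed field $\kk$ of characteristic zero. Symmetric tensor categories are as in \cite{EGNO}; in particular, they are abelian and rigid, their objects have finite length, and $\End(\one)=\kk$.

A \emph{signature} consists of a set of \emph{letters} with an involution $a\mapsto a^*$, positive integer \emph{weights} $|a|=|a^*|$, and a set of \emph{vertex types}. Each vertex type $\tau$ comes with a word $(\tau_1,\dots,\tau_r)$ in the letters. We allow $a=a^*$.

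A \emph{graph} consists of the following data:
\begin{itemize}
\item a finite set of \emph{vertices}, each with a type;
\item a finite set of \emph{ends}, each labelled by a letter, with an involution $h\mapsto\bar h$ which replaces the label $a$ by $a^*$;
\item for each \emph{port}, i.e., each pair $(x,i)$ where $x$ is a vertex of type $\tau$ and $1\le i\le r$, an end labelled by $\tau_i^*$.
\end{itemize}
A morphism of graphs is a map on vertices and a map on ends which preserve these data. Pushouts of graphs exist and are computed separately on vertices and on ends.

A \emph{network} is a graph in which the involution has no fixed points and different ports have different ends. The orbits of the involution are its \emph{edges}. An end which does not belong to a port is \emph{free}. An edge may have two free ends. A \emph{node} is a vertex or a free end, so every end is located at exactly one node. A connected component without free ends is called \emph{closed}.

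Edges and ends have the weights of their labels. For a set $S$ of nodes, let $w(S)$ be the total weight of the edges having exactly one end at $S$. This function is invariant under taking complements and is submodular:
\begin{equation}\label{subm}
w(S\cap S')+w(S\cup S')\le w(S)+w(S').
\end{equation}

Morphisms of networks need not be injective. We control them by level sets.

\begin{lemma}\label{level}
Let $\phi:D\to\Gamma$ be a morphism of networks, and let $S$ be a set of nodes of $D$ such that the free ends in $S$ are sent to free ends. For a node $x$ of $\Gamma$ let $m(x)$ be the number of elements of $S$ over $x$. Then
\[
\sum_{j\ge1}w(\{x:m(x)\ge j\})\le w(S).
\]
\end{lemma}

\begin{proof}
Let $e$ be an edge of $\Gamma$ with ends $h,\bar h$ at nodes $x,y$. It contributes $|m(x)-m(y)|\cdot|e|$ to the left side. Among the ends located at $S$, exactly $m(x)$ lie over $h$ and exactly $m(y)$ lie over $\bar h$. Hence at least $|m(x)-m(y)|$ edges over $e$ have exactly one end at $S$.
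\end{proof}

\subsection{Cuts and strips}
A network $\Gamma$ is \emph{polarized} if its free ends are divided into two sets $\partial^-\Gamma$ and $\partial^+\Gamma$. A \emph{cut} is a set of nodes which contains $\partial^-\Gamma$ and is disjoint from $\partial^+\Gamma$. A cut is \emph{minimal} if $w$ takes its smallest value on it. By \eqref{subm}, minimal cuts are closed under unions and intersections. So there is a smallest one $S_-$ and a largest one $S_+$.

Let $\Gamma_\downarrow$ consist of the vertices in $S_+$ and the edges with an end at $S_+$. Let $\Gamma_\uparrow$ consist of the vertices outside $S_-$ and the edges with an end outside $S_-$. The \emph{core} of $\Gamma$ is the network $C=\Gamma_\downarrow\cap\Gamma_\uparrow$. In these subnetworks, an end at a deleted vertex becomes free. We polarize them by calling a free end negative if in $\Gamma$ it is located at $S_-$, and positive if it is located outside $S_+$. Then $\Gamma$ is the pushout of $\Gamma_\downarrow\leftarrow C\to\Gamma_\uparrow$. The cuts of $\Gamma_\downarrow$, $\Gamma_\uparrow$ and $C$ correspond to the cuts $S$ of $\Gamma$ with $S\subset S_+$, with $S\supset S_-$, and with both properties, respectively. This correspondence preserves $w$.

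A \emph{strip} is a polarized network $R$ such that $\partial^-R$ and $\partial^+R$ have the same total weight $|R|$, and every cut $S$ satisfies $w(S)\ge|R|$. Each non-closed component of a strip meets both $\partial^-R$ and $\partial^+R$. The core $C$ of any polarized network is a strip, with $|C|=w(S_\pm)$.

\begin{lemma}\label{collar}
Let $A$ be a strip, $\Gamma$ a polarized network, and $\phi:A\to\Gamma$ a morphism. If $\phi(\partial^-A)\subset\partial^-\Gamma$ then $\phi$ factors through $\Gamma_\downarrow$. If $\phi(\partial^+A)\subset\partial^+\Gamma$ then $\phi$ factors through $\Gamma_\uparrow$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first claim. Let $A'$ be the set of vertices of $A$ sent outside $S_+$. We must show that $A'$ is empty, since every edge of $A$ has an end at a vertex or in $\partial^-A$.

Let $P$ be the cut of $A$ consisting of $\partial^-A$ and the vertices outside $A'$. It is sent into $S_+$. Give an end $h$ located at $A'$ the value $|h|$ if $\bar h\in\partial^+A$, the value $-|h|$ if $\bar h$ is located at $P$, and the value $0$ otherwise. The sum of the values is
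\[
\sigma=w(P\cup A')-w(P)=|A|-w(P)\le0 .
\]
Let $m(x)$ be the number of elements of $A'$ over a node $x$, and put $S_j=S_+\cup\{x:m(x)\ge j\}$. We claim that
\begin{equation}\label{sumcuts}
\sum_{j\ge1}\bigl(w(S_j)-w(S_+)\bigr)\le\sigma .
\end{equation}
Consider an edge $e$ of $\Gamma$ with ends at $x$ and $y$. If $x,y\in S_+$, it contributes to neither side. If $x\in S_+$ and $y\notin S_+$, it contributes $-m(y)|e|$ to the left side, while there are $m(y)$ ends at $A'$ over $e$, each of value at least $-|e|$. If $x,y\notin S_+$, it contributes $|m(x)-m(y)|\cdot|e|$ to the left side. In this case no end over $e$ is located at $P$, so all values over $e$ are nonnegative, and at least $|m(x)-m(y)|$ of them equal $|e|$. This proves \eqref{sumcuts}.

Each $S_j$ is a cut, so each term in \eqref{sumcuts} is nonnegative, hence zero. Thus $S_1$ is minimal, so $S_1=S_+$ and $A'$ is empty.
\end{proof}

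\subsection{Amalgamation classes}
A class $\cK$ of networks is an \emph{amalgamation class} if it contains all networks without vertices and satisfies the following axioms.
\begin{enumerate}
\item[(K1)] A network which admits a morphism to a member of $\cK$ belongs to $\cK$.
\item[(K2)] If $\Gamma$ is a polarized network and $\Gamma_\downarrow,\Gamma_\uparrow\in\cK$, then $\Gamma\in\cK$.
\item[(K3)] For each $n$, there are only finitely many isomorphism classes of members of $\cK$ whose free ends have total weight at most $n$.
\end{enumerate}

Members of $\cK$ have no closed components. Otherwise the disjoint unions of copies of such a component would lie in $\cK$ by (K1), contradicting (K3). Also $\cK$ is closed under disjoint unions: apply (K2) to $\Gamma_1\sqcup\Gamma_2$, taking the free ends of $\Gamma_1$ as negative and those of $\Gamma_2$ as positive.

\begin{example}\label{free}
Take two letters $a\ne a^*$ and one vertex type $(a,a^*,a^*)$, that is, a multiplication. The labels of the free ends determine the number of vertices. So the networks without closed components form an amalgamation class.
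\end{example}

For most signatures (K3) forces us to discard networks. A \emph{control function} is a function $f:\mathbb Z_{\ge0}\to\mathbb Z_{\ge0}$ with $f(0)=0$ and $f(n+1)\ge2f(n)$ for all $n$. It is nondecreasing and satisfies $f(n)+f(n')\le f(n+n')$. Call a network \emph{$f$-sparse} if
\[
\#U\le f(w(U))\quad\text{for every set $U$ of vertices.}
\]

\begin{proposition}\label{sparse}
If the signature is finite, then the class $\cK_f$ of $f$-sparse networks is an amalgamation class.
\end{proposition}

\begin{proof}
Axiom (K3) follows by taking $U$ to be the set of all vertices.

For (K1), let $D\to\Gamma$ be a morphism with $\Gamma$ sparse, and let $U$ be a set of vertices of $D$. Let $U_j$ be the set of vertices of $\Gamma$ with at least $j$ preimages in $U$. By Lemma~\ref{level},
\[
\#U=\sum_j\#U_j\le\sum_jf(w(U_j))\le f(w(U)).
\]

For (K2), let $U$ be a set of vertices of $\Gamma$. If $U\subset S_+$ or $U\cap S_-=\emptyset$, the required inequality holds by assumption. Otherwise $U\cup S_+$ is a cut strictly containing $S_+$, so $w(U\cup S_+)\ge w(S_+)+1$. Then \eqref{subm} gives $w(U\cap S_+)\le w(U)-1$. In the same way $w(U\setminus S_-)\le w(U)-1$. Hence
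\[
\#U\le\#(U\cap S_+)+\#(U\setminus S_-)\le2f(w(U)-1)\le f(w(U)).\qedhere
\]
\end{proof}

\subsection{The main theorem}
Suppose that in a symmetric tensor category we are given objects $X_a$, with dualities between $X_a$ and $X_{a^*}$ compatible with the symmetry, and morphisms
\[
T_\tau:\one\to X_{\tau_1}\otimes\cdots\otimes X_{\tau_r}.
\]
In particular, $X_a$ is orthogonal if $a=a^*$. A network $\Gamma$ whose free ends are numbered and have labels $a_1,\dots,a_n$ then defines, by contraction, a morphism
\[
[\Gamma]:\one\to X_{a_1}\otimes\cdots\otimes X_{a_n}.
\]

\begin{theorem}\label{main}
For every amalgamation class $\cK$ there is a symmetric tensor category $\cC_\cK$ over $\kk$ with data $X_a,T_\tau$ as above, such that:

(i) the morphisms $[\Gamma]$, for $\Gamma\in\cK$ taken up to isomorphisms preserving the numbering, form a basis of $\Hom(\one,X_{a_1}\otimes\cdots\otimes X_{a_n})$, and $[\Gamma]=0$ for $\Gamma\notin\cK$;

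(ii) every object is a subquotient of a finite direct sum of tensor words in the $X_a$;

(iii) the simple objects are indexed by the isomorphism classes of pairs $(C,\rho)$, where $C\in\cK$ is a strip and $\rho$ is an irreducible representation of its group $\Aut(C)$ of polarized automorphisms.
\end{theorem}

The proof occupies the next two sections.

\begin{corollary}\label{allsig}
Fix any finite signature and finitely many networks without closed components. There is a symmetric tensor category with tensors of this signature in which these networks are nonzero and satisfy no linear relations other than those coming from isomorphisms, while the invariants in tensor words are spanned by networks.
\end{corollary}

\begin{proof}
The given networks are $f$-sparse once $f(1)$ is large enough.
\end{proof}

\section{The category of diagrams}\label{s3}
From now on $\cK$ is an amalgamation class, and all strips belong to $\cK$.

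\subsection{Definition of the category}
Let $A,B$ be strips. For a pair of graph morphisms $A\to\Gamma\leftarrow B$, define its \emph{terminals} to be the ports of $\Gamma$, the elements of $\partial^-A$, and the elements of $\partial^+B$. There is an obvious map from the disjoint union of these three sets to the set of ends of $\Gamma$. We call the pair a \emph{prediagram} from $A$ to $B$ if this map is injective. We call it a \emph{diagram} if the map is bijective and $\Gamma$ is a network in $\cK$. A diagram is polarized by $\partial^-\Gamma=\partial^-A$ and $\partial^+\Gamma=\partial^+B$. The maps from $A$ and $B$ are not required to be injective, and their images may overlap.

We consider such pairs up to isomorphism and compose them by pushout. This composition is associative, with identities $A\to A\leftarrow A$.

\begin{lemma}\label{comp}
A composite of prediagrams is a prediagram. If it is a diagram, then so are both factors.
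\end{lemma}

\begin{proof}
Let $\Gamma''$ be the composite of $A\to\Gamma\leftarrow R$ and $R\to\Gamma'\leftarrow B$. Let $E$ be the set of ends of $\Gamma$ and $\Gamma'$ which do not come from terminals. First glue the sets of ends of $\Gamma$ and $\Gamma'$ along the ports of $R$ only. The result is the disjoint union
\[
\{\text{terminals of }\Gamma''\}\sqcup E\sqcup\partial^+R\sqcup\partial^-R .
\]
It remains to identify each $h\in\partial^+R$ with its image in $\Gamma'$, and each $h\in\partial^-R$ with its image in $\Gamma$. Draw an arrow from $h$ to this image. Each element of $\partial^\pm R$ has one outgoing arrow, and the other elements have none. So each connected component contains at most one element outside $\partial^\pm R$. Therefore $\Gamma''$ is a prediagram, and all its ends come from terminals if and only if $E$ is empty and the arrows form no cycles.

If $\Gamma''$ is a diagram, then $E$ is empty. Since $\Gamma$ and $\Gamma'$ map to $\Gamma''$, their involutions have no fixed points, and they belong to $\cK$ by (K1).
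\end{proof}

Let $\cN$ be the $\kk$-linear category whose objects are strips and whose morphisms are linear combinations of prediagrams, modulo the prediagrams which are not diagrams. By Lemma~\ref{comp} this is well defined, and diagrams form bases of the morphism spaces. These spaces are finite dimensional by (K3).

Disjoint union makes $\cN$ symmetric monoidal, with $\one=\emptyset$ and $\End(\one)=\kk$. It is rigid. The dual $R^*$ is $R$ with the opposite polarization, and both evaluation and coevaluation are the diagrams with $\Gamma=R$. The composites in the duality axioms are identities by direct computation of the pushouts. The adjunction $\Hom(A,B\otimes B')=\Hom(A\otimes B'^*,B)$ preserves diagrams and their underlying networks. We refer to it as \emph{bending}.

Let $X_a$ be the strip consisting of one edge, with positive end labelled $a$. A diagram from $\one$ to a word in the $X_a$ is simply a member of $\cK$ with numbered free ends. Let $T_\tau$ be the class of the prediagram with one vertex of type $\tau$ and a separate edge at each port. Then Theorem~\ref{main}(i) holds in $\cN$.

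\subsection{Factorization of diagrams}
Define the \emph{degree} of a strip $R$ to be the pair
\[
\deg R=(|R|,\,-\#\{\text{vertices of }R\}),
\]
ordered lexicographically. Then $\deg R^*=\deg R$. By (K3), there are only finitely many strips of degree at most $\deg R$, up to isomorphism.

\begin{lemma}\label{deg}
Let $\Gamma$ be a diagram from $A$ to $B$ with core $C$. Then $\deg C\le\deg B$. Equality holds if and only if $B\to\Gamma$ is a polarized isomorphism onto $C$, and then $\Gamma_\uparrow=C$. The same is true for $A$, with $\Gamma_\downarrow$ in place of $\Gamma_\uparrow$.
\end{lemma}

\begin{proof}
The complement $S$ of $\partial^+\Gamma$ is a cut with $w(S)\le|B|$, so $|C|\le|B|$. Suppose $|C|=|B|$. Then $S_+=S$, and no edge has both ends in $\partial^+\Gamma$. Hence $\Gamma_\uparrow=C$. By Lemma~\ref{collar} we get a morphism $\phi:B\to C$, which is bijective on positive free ends.

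Apply Lemma~\ref{level} to $\phi$ and the complement of $\partial^-B$, on which $w$ equals $|B|$. The set $\{m\ge1\}$ is the complement of a cut of $C$, so on it $w\ge|C|=|B|$. Therefore $w(\{m\ge2\})=0$. This set consists of vertices, and $C$ has no closed components, so it is empty. Thus $\phi$ is injective on vertices, and $\deg C\le\deg B$.

If the degrees are equal, then $\phi$ is bijective on vertices. Every edge of $C$ has an end at a vertex or in $\partial^+C$, so $\phi$ is surjective on ends. The ends of $B$ and of $C$ have the same total weight, so $\phi$ is an isomorphism. The converse is clear, and the claim about $A$ is symmetric.
\end{proof}

Call a diagram from $A$ to $B$ with core $C$ \emph{downward} if $\deg C=\deg B$, and \emph{upward} if $\deg C=\deg A$. By Lemma~\ref{deg}, the diagrams with both properties are exactly those given by isomorphisms of strips. Let $\Up(A,B)$ be the set of upward diagrams.

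\begin{proposition}\label{factor}
(i) Every diagram is the composite of a downward diagram $A\to C$ and an upward diagram $C\to B$. Conversely, every such composite is a diagram with core $C$, and it determines its two factors up to an isomorphism of $C$.

(ii) If a diagram is a composite of two diagrams through a strip $R$, then its core has degree at most $\deg R$.
\end{proposition}

\begin{proof}
(i) Let $\Gamma$ be a diagram with core $C$. By Lemma~\ref{collar} and (K1), we have diagrams $A\to\Gamma_\downarrow\leftarrow C$ and $C\to\Gamma_\uparrow\leftarrow B$. Both have core $C$, and their composite is $\Gamma$.

Conversely, let $\alpha:A\to C$ be downward and $\beta:C\to B$ upward. Then $C$ is embedded in both as the core, and the pushout $\Gamma$ is the union of $\alpha$ and $\beta$ along $C$. Every arrow in the proof of Lemma~\ref{comp} points to a terminal of $\Gamma$. So $\Gamma$ is a network with free ends $\partial^-A\sqcup\partial^+B$.

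Let $S_2$ consist of $\partial^-A$ and the vertices of $\alpha$, and let $S_1$ be obtained from $S_2$ by removing the vertices of $C$. Then $w(S_1)=w(S_2)=|C|$. For any cut $S$, the cuts $S\cap S_2$ and $S\cup S_2$ correspond to cuts of $\alpha$ and of $\beta$. Therefore
\[
w(S)\ge w(S\cap S_2)+w(S\cup S_2)-w(S_2)\ge|C|.
\]
If equality holds, then $S\cap S_2$ is minimal in $\alpha$, so it contains $S_1$, and $S\cup S_2$ is minimal in $\beta$, so it equals $S_2$. Thus $S_-=S_1$ and $S_+=S_2$. Hence $\Gamma_\downarrow=\alpha$ and $\Gamma_\uparrow=\beta$, and $\Gamma\in\cK$ by (K2).

(ii) We use induction on $\deg R$. If the first factor is downward and the second is upward, then the core is $R$ by (i). Otherwise one of them factors through a strip of smaller degree. Then so does the composite, with both factors being diagrams by Lemma~\ref{comp}.
\end{proof}

Thus for each degree $d$, the diagrams whose cores have degree less than $d$ span an ideal $\Hom^{<d}$ of the linear category $\cN$. The same holds for $\Hom^{\le d}$.

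\subsection{Reduced diagrams}
Call a diagram $A\to B\otimes B'$ \emph{reduced at $B$} if the bent diagram $A\otimes B'^*\to B$ is downward. We use the same term for any tensor factor of the target.

\begin{lemma}\label{nest}
A diagram $\Gamma:A\to B\otimes B'$ is reduced at $B$ if and only if its upward factor $\Gamma_\uparrow$ is reduced at $B$.
\end{lemma}

\begin{proof}
Let $Z$ be the complement of $S_-$ in $\Gamma$. The cuts of the bent diagram are the complements of the sets of nodes $Y$ which contain $\partial^+B$ and no other free ends. Let $Y$ minimize $w$ among such sets. Then $w(Y\cap Z)\ge w(Y)$, so $w(Y\cup Z)\le w(Z)$ by \eqref{subm}. Since $S_-$ is the smallest minimal cut of $\Gamma$, we get $Y\subset Z$.

Subsets of $Z$ have the same value of $w$ in $\Gamma$ and in $\Gamma_\uparrow$. So the minimizing sets $Y$ are the same in both, and the two bent diagrams have the same core.
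\end{proof}

\section{The tensor category of an amalgamation class}\label{s4}

\subsection{An exceptional collection}
Let $\cT$ be the additive Karoubian envelope of $\cN$, and let $\cD=K^b(\cT)$ be its bounded homotopy category. This is a rigid symmetric monoidal triangulated category. By a \emph{module} we mean a contravariant linear functor from $\cN$ to vector spaces. The Yoneda embedding identifies $\cD$ with the category of perfect complexes of modules. Let $\cD_{<d}$ be the thick subcategory generated by the strips of degree less than $d$.

For a strip $C$ of degree $d$, put
\[
K_C=\Hom^{<d}(-,C),\qquad \nabla_C=\Hom(-,C)/K_C .
\]
The space $\nabla_C(A)$ has a basis of downward diagrams $A\to C$. By Proposition~\ref{factor}, for any strip $B$ composition gives isomorphisms of modules
\begin{equation}\label{layers}
\Hom^{\le d}(-,B)/\Hom^{<d}(-,B)\cong\bigoplus_{\deg C=d}\kk\Up(C,B)\otimes_{\Aut(C)}\nabla_C ,
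\end{equation}
where the sum is over isomorphism classes. We call this finite filtration the \emph{core filtration}. As the characteristic is zero, each term in \eqref{layers} is a direct summand of a sum of copies of $\nabla_C$. By induction on the degree, $K_C\in\cD_{<\deg C}$ and $\nabla_C\in\cD$. Put $\Delta_C=(\nabla_{C^*})^*$. Then the cone of the natural map $\Delta_C\to C$ lies in $\cD_{<\deg C}$.

For a pair $\lambda=(C,\rho)$ as in Theorem~\ref{main}(iii), choose a primitive idempotent of type $\rho$ in $\kk\Aut(C)$. Let $C_\lambda,\Delta_\lambda,\nabla_\lambda$ be its images on $C,\Delta_C,\nabla_C$, and put $\deg\lambda=\deg C$.

\begin{lemma}\label{exc}
The space $\Hom(\Delta_\mu,\nabla_\lambda[n])$ is $\kk$ if $\mu=\lambda$ and $n=0$, and is zero otherwise. If $\deg\mu\le\deg\lambda$, the same is true for $\Hom(\nabla_\mu,\nabla_\lambda[n])$.
\end{lemma}

\begin{proof}
For a strip $A$, the space $\Hom(A,\nabla_C[n])$ is $\nabla_C(A)$ if $n=0$, and is zero otherwise. By Lemma~\ref{deg}, $\nabla_C(A)$ vanishes if $\deg A<\deg C$, and has a basis of isomorphisms $A\to C$ if $\deg A=\deg C$. In particular $\Hom(\cD_{<\deg\lambda},\nabla_\lambda)=0$. So for $\deg\mu\le\deg\lambda$ we may replace $\Delta_\mu$ or $\nabla_\mu$ by $C_\mu$, and the claims follow. For $\deg\mu>\deg\lambda$ use the dual statement $\Hom(\Delta_\mu,\cD_{<\deg\mu})=0$.
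\end{proof}

Thus the $\nabla_\lambda$ form an exceptional collection which generates $\cD$, and the $\Delta_\lambda$ form the dual collection. Each index has finitely many predecessors. We use the following standard consequence of the gluing of $t$-structures (\cite[\S1.4]{BBD}, \cite[\S2]{Be}; see also \cite[\S2]{FG}).

\begin{quote}
There is a bounded $t$-structure on $\cD$ such that $\cD^{\le0}$ is generated under extensions by the $\Delta_\lambda[n]$ with $n\ge0$, and $\cD^{\ge0}$ by the $\nabla_\lambda[n]$ with $n\le0$. Objects of its heart have finite length. The simple objects $L_\lambda$ are the images of the maps $H^0\Delta_\lambda\to H^0\nabla_\lambda$. The object $L_\lambda$ is the head of $H^0\Delta_\lambda$ and the socle of $H^0\nabla_\lambda$, and their other composition factors have smaller degree.
\end{quote}

We define $\cC_\cK$ to be this heart. Duality interchanges $\cD^{\le0}$ and $\cD^{\ge0}$, so it preserves $\cC_\cK$. Since the $\nabla_\lambda$ are modules, $\Hom(\nabla_\mu,\nabla_\lambda[n])=0$ for $n<0$. Hence $\nabla_\mu\in\cD^{\le0}$, so $\nabla_\mu\in\cC_\cK$, and by duality $\Delta_\mu\in\cC_\cK$.

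\subsection{The tensor product}
Let $\cF\subset\cD$ be the closure of the objects $\nabla_C$ under extensions and direct summands. Objects of $\cF$ are modules, and they also belong to $\cC_\cK$. A triangle with all terms in $\cF$ is a short exact sequence in both senses. By \eqref{layers}, $\cF$ contains $\cT$ and all $K_C$. By Lemma~\ref{exc},
\begin{equation}\label{vanish}
\Hom(M^*,M'[n])=0\quad\text{for }M,M'\in\cF,\ n\ne0.
\end{equation}

\begin{proposition}\label{tensor}
The category $\cF$ is closed under tensor products. For strips $B_1,\dots,B_r,B$, the module
\[
\nabla_{B_1}\otimes\cdots\otimes\nabla_{B_r}\otimes B
\]
is the quotient of $\Hom(-,B_1\otimes\cdots\otimes B_r\otimes B)$ by the span of the diagrams which are not reduced at some $B_i$.
\end{proposition}

\begin{proof}
Denote this quotient by $N(B_1,\dots,B_r;B)$. It is a module by Proposition~\ref{factor}(ii). By Lemma~\ref{nest}, the filtration induced on it by the core filtration has the layers \eqref{layers}, with the set of upward diagrams replaced by the subset of those reduced at every $B_i$. Hence $N(B_1,\dots,B_r;B)\in\cF$.

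For a strip $A$ we have
\[
\Hom(A,\nabla_{B_1}\otimes B[n])=\Hom(A\otimes B^*,\nabla_{B_1}[n]).
\]
So $\nabla_{B_1}\otimes B=N(B_1;B)$. Likewise $K_{B_1}\otimes B$ is the submodule spanned by the diagrams not reduced at $B_1$. In particular $\cF\otimes\cT\subset\cF$. For $M,M'\in\cF$ and $n\ne0$, \eqref{vanish} now gives
\[
\Hom(A,M\otimes M'[n])=\Hom\bigl((A^*\otimes M)^*,M'[n]\bigr)=0 .
\]
Thus $M\otimes M'$ is a module. Consequently, tensoring a short exact sequence in $\cF$ with an object of $\cF$ gives a short exact sequence of modules.

Apply this to the sequences $0\to K_{B_i}\to B_i\to\nabla_{B_i}\to0$. We find that $\nabla_{B_1}\otimes\nabla_{B_2}$ is the quotient of the module $B_1\otimes B_2$ by the sum of $K_{B_1}\otimes B_2$ and $B_1\otimes K_{B_2}$. This is $N(B_1,B_2;\one)$, which lies in $\cF$. So $\cF$ is closed under tensor products. The same argument then applies to any number of factors.
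\end{proof}

In particular,
\begin{equation}\label{upbasis}
\Hom(\Delta_C,B)=\Hom(\one,\nabla_{C^*}\otimes B)=\kk\Up(C,B).
\end{equation}
Every simple object is a quotient of some $\Delta_C$. So a morphism in $\cC_\cK$ is a monomorphism if it is injective on $\Hom(\Delta_C,-)$ for all $C$.

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{tensor}, $\cD^{\ge0}$ is closed under tensor products. By duality, so is $\cD^{\le0}$. Hence $\cC_\cK$ is closed under tensor products and duals, and the tensor product is exact on it. Its objects have finite length, its morphism spaces are finite dimensional, and $\End(\one)=\kk$. So it is a symmetric tensor category. It contains $\cN$ as a full monoidal subcategory, which gives (i). Part (iii) is the description of the simple objects above.

For (ii), every object is the zeroth cohomology of a bounded complex in $\cT$, hence a subquotient of a sum of strips. Let $R$ be a strip and let $Q$ be the word formed by the labels of $\partial^+R$. The network $R$ itself defines a diagram $j:R\to Q$. Composition with $j$ preserves the network $\Gamma$ of a diagram with target $R$, and forgets the morphism $R\to\Gamma$. That morphism is determined by its restriction to $\partial^+R$, since every component of $R$ meets $\partial^+R$. So $j$ maps $\Up(C,R)$ injectively to $\Up(C,Q)$. By \eqref{upbasis}, $j$ is a monomorphism.
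\end{proof}

\begin{remark}
Let $R$ be a strip with at least one vertex, and let $P,Q$ be the words on its two sides. The morphism $P\to Q$ defined by this network factors through the object $R$, whose composition factors have smaller degree than $P$ and $Q$. So it is neither a monomorphism nor an epimorphism, although $P$ and $Q$ have equal weights. For generic tensors on vector spaces one would instead expect such maps to be invertible.
\end{remark}

\section{Commutative algebras and derivations}\label{s5}

\subsection{Commutative algebras}
In this subsection algebras are objects of $\cC_\cK$, so they have finite length. An object is \emph{trivial} if it is a direct sum of copies of $\one$.

\begin{theorem}\label{connected}
A commutative algebra in $\cC_\cK$ without nonzero nilpotent ideals is a product of copies of $\one$. In particular, $\cC_\cK$ has no nontrivial \'etale algebras.
\end{theorem}

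\begin{proof}
Let $A$ be a commutative algebra which is not a trivial object. We will find a nonzero nilpotent subobject. It generates a nilpotent ideal, so this suffices.

We have $\one=\Delta_\emptyset=\nabla_\emptyset$, so $\Ext^1(\Delta_C,\one)=0$ for all $C$, including $C=\emptyset$. Hence the quotient of $A$ by its maximal trivial subobject contains some $L_\lambda\ne\one$, and the surjection $\Delta_\lambda\to L_\lambda$ lifts to $A$. So there is a nonzero morphism $\Delta_C\to A$ with $C\ne\emptyset$. Let $\mu_n:\Delta_C^{\otimes n}\to A$ be its $n$-fold product.

Define the weight of $L_{(B,\rho)}$ to be $|B|$, and let $d$ be the largest weight of a composition factor of $A$. We claim that $\mu_n=0$ for $n>3d+1$. Suppose not. Embedding a simple quotient of $\im\mu_n$ into some $\nabla_B$, we obtain a nonzero morphism
\[
\phi\in\Hom(\Delta_C^{\otimes n},\nabla_B)=\Hom(\one,\nabla_{C^*}^{\otimes n}\otimes\nabla_B).
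\]
By Proposition~\ref{tensor}, this space has a basis of diagrams reduced at all $n+1$ factors. Let $\Gamma$ be a diagram occurring in $\phi$. For $J\subset\{1,\dots,n\}$, let $\Gamma_J$ be obtained by bending the factors indexed by $J$ into the source.

\emph{The core of every $\Gamma_J$ has weight at most $d$.} Since $A$ is commutative, the bent morphism
\[
\phi_J:\Delta_C^{\otimes J}\to N:=\nabla_{C^*}^{\otimes(n-\#J)}\otimes\nabla_B
\]
factors through $\im\mu_{\#J}\subset A$. So the composition factors of its image have weight at most $d$. Let $N'\subset N$ be the step of the core filtration given by the cores of weight at most $d$. Then $N'\in\cF$, and $N/N'$ is filtered by objects $\nabla_\lambda$ whose socles have weight greater than $d$. Thus $\phi_J$ lands in $N'$. The restriction map
\[
\Hom(C^{\otimes J},N')\to\Hom(\Delta_C^{\otimes J},N')
\]
is obtained by evaluating at $\one$ the surjection of modules $(C^*)^{\otimes J}\otimes N'\to\nabla_{C^*}^{\otimes J}\otimes N'$. So it is surjective. Therefore $\phi_J$ is a combination of diagrams with cores of weight at most $d$, modulo diagrams which are not reduced. This proves the assertion.

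\emph{The core of some $\Gamma_J$ has weight at least $(n-1)/3$.} Identify the free ends of the $i$-th factor $C^*$ to one point $p_i$, and the free ends of $B$ to one point $p_0$. We obtain an ordinary graph. Since $\Gamma$ is reduced at the $i$-th factor and $|C|>0$, the component of $p_i$ contains some other $p_j$, for each $i\ge1$. In a tree, any even set of points can be divided into pairs joined by edge-disjoint paths: take a pairing of minimal total length. Applying this to spanning trees of the components, we find at least $(n-1)/3$ disjoint pairs among $p_1,\dots,p_n$ joined by edge-disjoint paths. Let $J$ contain exactly one index from each pair. Then every cut of $\Gamma_J$ is crossed by all these paths.

The two assertions contradict $n>3d+1$. Finally, an \'etale algebra is a product of simple algebras (see \cite{HS2}), so it has no nonzero nilpotent ideals.
\end{proof}

\subsection{Derivations}
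Let $\cC$ be a symmetric tensor category and $W$ an ind-object. A \emph{derivation of $\cC$ with parameter $W$} is a natural family of morphisms $\delta_V:W\otimes V\to V$, for $V\in\cC$, which satisfies the Leibniz rule on tensor products. Derivations are the points of the Lie algebra of the fundamental group of $\cC$, in the sense of \cite[\S8]{De1}. So this Lie algebra is zero precisely when all derivations vanish.

For the rest of the paper take the signature with one letter $a=a^*$ of weight $1$ and one vertex type $(a,a,a)$. Let $f$ be a control function with $f(2)=0$ and $f(3)\ge1$. Write $\cC_f$ for $\cC_{\cK_f}$. This category is generated by an orthogonal object $X$, and contains a nonzero tensor $T:\one\to X^{\otimes3}$.

\begin{theorem}\label{lie}
The object $X$ is simple, and every derivation of $\cC_f$ is zero.
\end{theorem}

\begin{proof}
An $f$-sparse network with at most two free ends has no vertices. So the only strips of weight at most $1$ are $\one$ and $X$, and $\Hom(\one,X)=0$. Hence $\Delta_X=X=\nabla_X$, and this object is simple.

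Identify $X\otimes X^*$ with $X\otimes X$. Let $r_i:X\otimes X\to X^{\otimes3}$ be given by applying an endomorphism of $X$ to the $i$-th leg of $T$, and put $r=r_1+r_2+r_3$. For a derivation $\delta$, naturality with respect to $T$ says that $r$ kills the morphism $W\to X\otimes X$ adjoint to $\delta_X$. We will show that $r$ is a monomorphism. Then $\delta_X=0$, and $\delta=0$ by Theorem~\ref{main}(ii).

Let $\gamma\in\Up(C,X\otimes X)$. The network $r_i\gamma$ is obtained as follows. The first target end of $\gamma$ becomes the $i$-th target end. The second is attached to a new vertex $x$, which is joined to the other two target ends. For every set $U$ of vertices containing $x$, and for every cut $U$ containing $x$, we have
\[
w(U)\ge w(U\setminus\{x\})+1 .
\]
It follows that $r_i\gamma$ is $f$-sparse, because $f(3)\ge1$ and $f(n+1)\ge f(n)+1$ when $f(n)\ge1$. It also follows that minimal cuts avoid $x$. Hence $r_i\gamma$ has the same core as $\gamma$, and is upward.

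For fixed $i$, the diagram $r_i\gamma$ determines $\gamma$. Suppose $r_i\gamma=r_j\gamma'$ with $i\ne j$. Then one vertex is joined to all three target ends, so the two target ends of $\gamma$ are joined by an edge. Every component of an upward diagram meets the target, so $C=\emptyset$. Thus for $C\ne\emptyset$ all the diagrams $r_i\gamma$ are distinct. For $C=\emptyset$ the only $\gamma$ is the coevaluation, and $r\gamma=3T\ne0$. By \eqref{upbasis}, $r$ is injective on $\Hom(\Delta_C,X\otimes X)$ for all $C$, so it is a monomorphism.
\end{proof}

\subsection{Continuum many examples}

\begin{corollary}\label{many}
There are continuum many pairwise inequivalent symmetric tensor categories over $\kk$, each generated by a simple orthogonal object with a nonzero trilinear form, which have no nontrivial \'etale algebras and whose fundamental groups have zero Lie algebra.
\end{corollary}

\begin{proof}
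By Theorems~\ref{connected} and~\ref{lie}, it suffices to find continuum many inequivalent categories $\cC_f$. Take $f(2)=0$ and $f(3)=3$, so that $f(n)\ge n^2/4$ for $n\ge3$. Put $b_f(n)=\dim\Hom(\one,X^{\otimes n})$. This number depends only on $f(0),\dots,f(n)$, since a sparse network with $n$ free ends has at most $f(n)$ vertices. We claim that for $n=2m$ with $m$ even, $b_f(n)$ is unbounded as $f(n)$ grows with the earlier values fixed.

Partition the edges of the complete graph on $m$ points into $m-1$ perfect matchings. Take $m$ parallel strands, and join them by layers of rungs, running through these matchings cyclically for as long as desired. This gives arbitrarily large trivalent networks with $n$ free ends.

Let $U$ be a nonempty set of vertices with $w(U)<n$. Suppose $U$ meets $s$ strands, consists of $p$ maximal runs of consecutive vertices, and has $q$ rungs leaving it. Then $w(U)=2p+q$, so $s\le p\le m-1$. The rungs at any $s$ consecutive vertices of a run lead to $s$ different other strands, so at least one of them leaves $U$. Hence $w(U)\ge3$ and
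\[
\#U\le s(p+q)\le p(p+q)\le w(U)^2/4\le f(w(U)).
\]
So such a network is $f$-sparse as soon as $f(n)$ is at least its number of vertices. This proves the claim.

Choosing $f$ recursively, with two options at each $n$ divisible by $4$, we obtain continuum many different sequences $b_f$. Each $\cC_f$ has countably many simple objects, and $X$ is one of them. So an equivalence class of categories accounts for at most countably many of these sequences.
\end{proof}

\begin{remark}
Suppose $\cC$ has moderate growth, no nontrivial \'etale algebras and no nonzero derivations. By \cite{De2}, $\cC=\mathrm{Rep}(G,z)$ for an affine supergroup scheme $G$ with parity element $z$. The absence of derivations makes $G$ a profinite group. The absence of \'etale algebras then gives $G=\langle z\rangle$. So $\cC$ is $\mathrm{Vec}$ or $\mathrm{sVec}$, and the categories in Corollary~\ref{many} have no counterpart in moderate growth.
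\end{remark}

\end{document}
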